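\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\F{\mathbb F}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cF{\mathcal F}\def\cN{\mathcal N}
\def\cB{\mathcal B}\def\cT{\mathcal T}\def\cZ{\mathcal Z}
\def\eps{\varepsilon}\def\Kr{K_{\rm rot}}\def\Kt{K_{\rm tr}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[Singular Curves of the Harmonic Map Heat Flow]{Singular Curves of the Harmonic Map Heat Flow into the Two-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
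We prove that, wherever its Gaussian density is less than two, a suitable weak solution of the harmonic map heat flow from three dimensions into $S^2$ is singular only along smooth curves and on a countable set. The bound two is sharp. The asymptotics along the curves, which contain the velocity of the defect, are governed by the spectrum of an operator on the cross-section. On a torus, suitable solutions with such defects are unique as long as no other singularities occur. The proofs rest on the choice of a closed extension of the Jacobi operator of $x/|x|$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

The subject of this article is the harmonic map heat flow
\begin{equation}\label{HF}
u_t=\tau(u):=\Delta u+|\nabla u|^2u
\end{equation}
for maps from a flat three-dimensional domain into $S^2$. It is the gradient flow of $E(u)=\frac12\int|\nabla u|^2$ and the simplest model for the relaxation of a nematic liquid crystal. The singularities of minimizers of $E$ are well understood. They are isolated, and each is modelled on the \emph{hedgehog} $x/|x|$, up to an orthogonal map \cite{SU,BCL,Si}. For the flow, the existing theory bounds the size of the singular set, but it leaves the following question open:
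\begin{quote}
Do the point defects of a weak solution travel along smooth curves? If so, what determines their velocity, and is the solution unique in their presence?
\end{quote}
We answer it wherever the Gaussian density is less than twice that of the hedgehog.

The method comes from the work of Roidos and Schrohe \cite{RS} on the porous medium equation on conic manifolds. They enlarge the minimal domain of the cone Laplacian by asymptotics spaces read off from the spectrum of the cross-section, prove maximal regularity for this extension, and show that the nonlinearity respects the added terms. Here the domain is smooth and the solution itself creates the cone. We add six asymptotic terms, three of them unbounded. In the nonlinear problem they become rotations of the target and motions of the defect.

The next three subsections fix the setting. The results are stated in Section \ref{results}.

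\subsection{Suitable weak solutions}
A map $v\in H^1(\Omega;S^2)$ is \emph{stationary with tension} $f\in L^2$ if $\tau(v)=f$ in distributions and
\begin{equation}\label{stat}
\int\Big(\tfrac12|\nabla v|^2\dv X-\partial_iv\cdot\partial_jv\,\partial_iX^j\Big)=\int f\cdot(X\cdot\nabla)v,\qquad X\in C_c^\infty(\Omega;\R^3).
\end{equation}
An $S^2$-valued map $u$ on an open subset of space-time is a \emph{suitable solution} if locally $u_t\in L^2_tL^2_x$ and $\nabla u\in L^\infty_tL^2_x$, if $u(t)$ is stationary with tension $u_t(t)$ for almost every $t$, and if
\begin{equation}\label{LEI}
\partial_t\tfrac12|\nabla u|^2+|u_t|^2\le\dv(u_t\cdot\nabla u)
\end{equation}
in distributions. This is the usual class for partial regularity \cite{Fe,CLL,LW}. A point is \emph{singular} if $u$ is not smooth near it.

Let $G_s$ be the heat kernel of $\R^3$. For $p=(x_0,t_0)$ and a cut-off $\chi$ equal to $1$ near $x_0$, put
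$$
\Psi(p,s)=s\int\chi^2|\nabla u(x,t_0-s)|^2G_s(x-x_0)\,dx,\qquad \Theta(p)=\operatorname*{ess\,lim}_{s\to0}\Psi(p,s).
$$
The \emph{Gaussian density} $\Theta$ is upper semicontinuous. For a static solution $\psi(x/|x|)$ it equals $|\deg\psi|$ on the time axis.

\subsection{Hedgehogs and their Jacobi operator}
We write $r,\omega$ for polar coordinates, $h(x)=x/|x|$, $h_\xi=h(\cdot-\xi)$ and $P_v=I-v\otimes v$. An $S^2$-valued map $v$ is a \emph{hedgehog map} with \emph{defects} $\xi_1,\dots,\xi_N$ if it is locally $H^2$ away from these points and $v-R_jh_{\xi_j}\in H^2$ near $\xi_j$ for some $R_j\in O(3)$. Since $|v|=1$, this difference vanishes at $\xi_j$.

On fields $z\perp h$, the linearization of $\tau$ at $h$ is the cone operator
\begin{equation}\label{Jac}
\cL z=P_h\Delta z+|\nabla h|^2z=r^{-2}\big((r\partial_r)^2+r\partial_r-\Lambda\big)z .
\end{equation}
Here $\Lambda+2$ is the nonnegative Hodge Laplacian on vector fields on $S^2$. Thus $\Lambda$ has the eigenvalues $\ell(\ell+1)-2$, $\ell\ge1$, and the \emph{indicial roots} of $\cL$ are
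$$
\mu_\ell^\pm=-\tfrac12\pm\sqrt{\ell(\ell+1)-\tfrac74}.
$$
In particular $\mu_1^+=0$, $\mu_1^-=-1$ and $\mu_2^+=(\sqrt{17}-1)/2\approx1.56$. The kernel of $\Lambda$ is the orthogonal sum of
$$
\Kr=\{a\times\omega:a\in\R^3\}\quad\text{and}\quad\Kt=\{P_\omega c:c\in\R^3\}.
$$

\subsection{Closed extensions}
Let $\cH^{k,\gamma}$ be the Mellin Sobolev spaces of Section \ref{mellin}. Near the origin, the maximal domain of $\cL$ in $L^2$ consists of the fields
\begin{equation}\label{max}
\phi=z+Y_0+r^{-1}Y_{-1},\qquad z\in\cH^{2,2},\quad Y_0,Y_{-1}\in\ker\Lambda .
\end{equation}
The Friedrichs extension requires $Y_{-1}=0$, which would pin the defect. We require instead
\begin{equation}\label{ext}
Y_0\in\Kr,\qquad Y_{-1}\in\Kt .
\end{equation}
The term $Y_0$ rotates the hedgehog, and $r^{-1}P_\omega c=c\cdot\nabla h$ translates it. The excluded terms $Y_0\in\Kt$ violate the linearization of \eqref{stat}.

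\subsection{Previous work}
Chen and Struwe \cite{CS} obtained global weak solutions as limits of the Ginzburg--Landau flow
\begin{equation}\label{GL}
u_t=\Delta u+\eps^{-2}(1-|u|^2)u .
\end{equation}
Their singular sets have locally finite parabolic $3$-measure. For suitable solutions this measure is zero, by Feldman \cite{Fe} and Chen, Li and Lin \cite{CLL}. Lin and Wang \cite{LW3,LW} analysed the energy that is lost in weak limits. The singular set was stratified further in \cite{CHN}, and its time slices were shown to be rectifiable in \cite{FWWZ}. None of these results gives regularity of the singular set in time. The motion of point defects has been studied formally \cite{PR} and numerically \cite{LZZ}. The closest rigorous result known to us is elliptic: Hardt and Lin \cite{HL} showed that the singularity of $x/|x|$ persists in minimizers with nearby boundary values.

Weak solutions are not unique \cite{Co,BCGS,BDP}. Struwe \cite{St} asked whether the monotonicity formula restores uniqueness. For general targets it does not \cite{GR,GGM}. The positive results in \cite{Wa,HW} assume smallness of a scale-invariant quantity, which a point defect violates.

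\subsection{Main results}\label{results}
\begin{definition}
A point $(x_0,t_0)$ is a \emph{hedgehog point} of $u$ if it has a neighborhood $B\times I$ with smooth maps $\xi:I\to B$ and $R:I\to O(3)$, $\xi(t_0)=x_0$, such that the following holds. The map $u$ is smooth off the graph of $\xi$. The norms $\|u(t)-R(t)h_{\xi(t)}\|_{H^2(B)}$ and $\|u_t(t)\|_{L^2(B)}$ are bounded. For each $t\in I$ and $\eps>0$,
\begin{equation}\label{exp}
R(t)^{-1}u(\xi(t)+r\omega,t)=\omega-\frac r2P_\omega\dot\xi(t)+r^{\mu_2^+}Y(t,\omega)+O(r^{2-\eps}),\qquad\Lambda Y=4Y .
\end{equation}
\end{definition}

At such a point $\Theta=1$. Integrating \eqref{exp} over $S^2$ gives the law of motion
$$
\dot\xi(t)=-\frac3{4\pi}R(t)^{-1}\lim_{r\to0}\frac1r\int_{S^2}u(\xi(t)+r\omega,t)\,d\omega .
$$
Every velocity occurs; see Remark \ref{wave}.

\begin{theorem}\label{main}
Let $u$ be a suitable solution in an open subset of $\R^3\times\R$. In the open set $\{\Theta<2\}$, every singular point outside a relatively closed countable set $\cZ$ is a hedgehog point. In particular, the singular set in $\{\Theta<2\}\setminus\cZ$ is a smooth curve transversal to the time slices, possibly with several components.
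\end{theorem}

The bound is sharp. If $\psi$ is the map $\zeta\mapsto\zeta^2$ of the Riemann sphere, then $\psi(x/|x|)$ is a static suitable solution. It has density $2$ on the time axis and no hedgehog points. We do not know whether $\cZ$ is always discrete.

The theorem also covers the Chen--Struwe solutions, which are not known to be suitable in general. Put $e_\eps(u)=|\nabla u|^2+\frac1{2\eps^2}(1-|u|^2)^2$.

\begin{corollary}\label{CSc}
Let $u$ be a weak limit of solutions $u_\eps$ of \eqref{GL} with locally bounded energy, such that the measures $e_\eps(u_\eps)\,dx\,dt$ converge. Let $\Theta^*$ be the Gaussian density of the limit measure. In the open set $\{\Theta^*<2\}$ the gradients converge strongly in $L^2_{loc}$, $u$ is suitable, and Theorem \ref{main} applies. This set is all of $\R^3\times(0,\infty)$ if the $u_\eps$ are the bounded solutions with initial value $u_0\in H^1_{loc}(\R^3;S^2)$ and
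\begin{equation}\label{entropy}
\sup_{x_0,\,s}\ s\int|\nabla u_0|^2G_s(x-x_0)\,dx<2 .
\end{equation}
\end{corollary}

Theorem \ref{main} is derived from the following regularity theorem. It assumes closeness to the hedgehog only in the past.

\begin{theorem}\label{reg}
For every $E_0$ there are $\eps,\rho>0$ with the following property. If $u$ is a suitable solution in $B_4\times(-2,1)$ with
$$
\int_{-2}^1\int_{B_4}|\nabla u|^2\le E_0,\qquad\int_{-2}^0\|u(t)-h\|^2_{H^1(B_4)}\,dt\le\eps,
$$
then its singular set in $B_1\times(-\rho,\rho)$ is a single smooth curve of hedgehog points.
\end{theorem}

Finally, let $\T$ be a flat three-torus. A suitable solution on $\T\times(0,T)$ has the \emph{initial value} $u_0$ if $u(t)\to u_0$ in $L^2$ and $\operatorname{ess\,limsup}E(u(t))\le E(u_0)$ as $t\to0$. For this class and for hedgehog data, Struwe's question has a positive answer.

\begin{theorem}\label{uniq}
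Let $u_0$ be a hedgehog map on $\T$. For some $T>0$ there is a suitable solution on $\T\times(0,T)$ with initial value $u_0$ all of whose singular points are hedgehog points. On any interval $(0,T)$ on which such a solution exists, it is the only suitable solution with initial value $u_0$.
\end{theorem}

\section{Proofs}

The labels (R1)--(R6) refer to the known results collected in Section \ref{quoted}.

\subsection{Outline of the proof of the main theorem}
Theorem \ref{main} follows from Theorem \ref{reg} by a blow-up argument. To prove Theorem \ref{reg} we transplant the solution to a torus. This produces the equation
\begin{equation}\label{F}
u_t=\tau(u)+P_ug\qquad\text{on }\T,
\end{equation}
where $g$ is smooth and vanishes within a fixed distance of the defects.

A set of hedgehog maps on $\T$ is \emph{bounded} if there are $\varrho,C>0$ such that, for each of its elements, the defects have mutual distance at least $4\varrho$ and
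$$
\|v-R_jh_{\xi_j}\|_{H^2(B_{2\varrho}(\xi_j))}\le C,\qquad\|v\|_{H^2(\T\setminus\bigcup B_\varrho(\xi_j))}\le C .
$$
For fixed $\varrho$ and $C$ these maps form a compact subset of $H^1$, on which $\xi_j$ and $R_j$ depend continuously on $v\in L^2$. A \emph{hedgehog flow} is a solution of \eqref{F} with values in a bounded set and with $u_t\in L^\infty_tL^2_x$.

In Sections \ref{lin} and \ref{nonlin} we use the extension \eqref{ext} to construct a regular solution. In Section \ref{unique} we show that every hedgehog flow coincides with it. Sections \ref{ell} and \ref{slope} show that a weak solution which starts close to a hedgehog map is a hedgehog flow. We first record the converse direction.

\begin{lemma}\label{suit}
A hedgehog map is stationary with tension in $L^2$. A solution of \eqref{HF} that is smooth except at hedgehog points is suitable.
\end{lemma}

\begin{proof}
Write $v=Rh+w$ near a defect. Then
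\begin{equation}\label{diff}
\tau(v)=\Delta w+|\nabla h|^2w+\big(\nabla(v+Rh)\cdot\nabla w\big)v,
\end{equation}
which is in $L^2$ by Hardy's inequality. Identity \eqref{stat} and equality in \eqref{LEI} hold away from the defects. Multiply the test function by a radial cut-off that vanishes in $B_\rho(\xi)$ and equals $1$ outside $B_{2\rho}(\xi)$. The extra terms vanish for $v=Rh$ and a constant test function, because $\partial_rh=0$ and $\int_{S^2}\omega=0$. What remains is bounded by $C\rho^{1/2}$ and, in \eqref{LEI}, additionally by $C\|u_t\|_{L^2}\|\nabla w/r\|_{L^2(B_{2\rho})}$. Now let $\rho\to0$.
\end{proof}

\subsection{Maximal regularity for the Jacobi operator}\label{lin}
Fix $u_0$ in a bounded set. By mollifying away from the defects we find a map $\bar u$ into $S^2$ that is smooth off the defects, equals $R_jh_{\xi_j}$ in $B_{2r_*}(\xi_j)$, and satisfies $|u_0-\bar u|\le1$. We take $r_*$ so small that $g=0$ in these balls. Let $Q_0$ be the shortest rotation taking $\bar u$ to $u_0$. By Lemma \ref{module},
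$$
u_0=Q_0\bar u,\qquad Q_0\in H^2(\T;SO(3)),\qquad Q_0(\xi_j)=I .
$$
We write all formulas for one defect at the origin with $R=I$. In general each defect contributes its own copy of the terms concerned. The constants in this subsection and the next depend only on the bounded set and on $g$, unless indicated otherwise.

Let $\cL=P_{\bar u}\Delta+|\nabla\bar u|^2$ and $X_0=\{\phi\in L^2(\T;\R^3):\phi\perp\bar u\}$. Let $X_1$ be the space of $\phi\in X_0$ that are $H^2$ away from the defect and satisfy \eqref{max} and \eqref{ext} near it. Its norm is the $H^2$-norm of the regular part plus $|Y_0|+|Y_{-1}|$. For $T\le1$ put
$$
\E(X)=\{\phi\in W^{1,8}(0,T;X_0)\cap L^8(0,T;X_1):\phi(0)=0\},\qquad\F=L^8(0,T;X_0).
$$

\begin{lemma}\label{MR}
The operator $\cL$ with domain $X_1$ is self-adjoint and bounded above. The map $\partial_t-\cL:\E(X)\to\F$ is an isomorphism, and its inverse is bounded uniformly in $T$.
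\end{lemma}

\begin{proof}
Interior regularity and Lemma \ref{Kon} with $\gamma=0$, $\gamma'=2$ show that the maximal domain is given by \eqref{max}, with an estimate by the graph norm. Fields vanishing near the defect are dense in $\cH^{2,2}$. Hence Green's formula on the maximal domain reads
$$
\langle\cL\phi,\phi'\rangle-\langle\phi,\cL\phi'\rangle=\langle Y_{-1},Y_0'\rangle_{L^2(S^2)}-\langle Y_0,Y_{-1}'\rangle_{L^2(S^2)} .
$$
The subspace \eqref{ext} is its own annihilator for this form, so $\cL$ is self-adjoint on $X_1$. If $\phi\in X_1$ is supported in $B_{r_*}$ and $\psi=r\phi$, then
$$
-\langle\cL\phi,\phi\rangle=\int_0^\infty\int_{S^2}\big(|\psi_r|^2+r^{-2}\Lambda\psi\cdot\psi\big)\,d\omega\,dr\ge0,
$$
because the boundary term $\langle Y_0,Y_{-1}\rangle$ vanishes. A partition of unity gives $\cL\le C$. The last assertion follows from (R6).
\end{proof}

Next we express the elements of $X_1$ by infinitesimal displacements and rotations. Let $r_0\le r_*$, to be chosen later. We consider pairs $y=(\eta,A)$ of $\R^3$-valued functions, where $\eta=\eta(r)$ vanishes for $r\ge r_0$ and $A$ is defined on $\T$. Set
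$$
\mathcal Y_0=L^2(dr)\times L^2(\T),\qquad\mathcal Y_1=\{\eta\in H^2(0,\infty):\eta'(0)=0\}\times H^2(\T),
$$
and define $\E(\mathcal Y)$ in the same way as $\E(X)$. We call $(\eta|_{r=0},A|_{x=0})$ the \emph{trace} of $y$. Put
$$
\Pi y=A\times\bar u-\eta\cdot\nabla\bar u .
$$

\begin{lemma}\label{Pi}
The map $\Pi:\E(\mathcal Y)\to\E(X)$ is bounded independently of $r_0$ and $T$, and $\Pi y$ determines the trace of $y$. It has a right inverse $J$, which acts at each time separately, with norm at most $C+C(r_0)T$.
\end{lemma}

\begin{proof}
Let $\chi(r)$ be a cut-off at scale $r_0$, and define
\begin{gather*}
\eta=-\frac{3\chi r}{8\pi}\int_{S^2}\phi(r\omega)\,d\omega,\qquad a=\frac{3\chi}{8\pi}\int_{S^2}\omega\times\phi(r\omega)\,d\omega,\\
z=\phi-\Pi(\eta,a),\qquad J\phi=(\eta,a+\bar u\times z).
\end{gather*}
Then $\Pi J\phi=\phi$. Since $\eta\cdot\nabla\bar u=r^{-1}P_\omega\eta$, both maps are bounded between $X_0$ and $\mathcal Y_0$, uniformly in $r_0$.

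By Hardy's inequality, a function $\beta(r)$ lies in $H^2(0,r_*)$ with $\beta(0)=\beta'(0)=0$ if and only if the radial function $\beta/r$ lies in $\cH^{2,2}$. Hence $\Pi y\in X_1$ for $y\in\mathcal Y_1$, with $Y_0=A(0)\times\omega$ and $Y_{-1}=-P_\omega\eta(0)$. Conversely, spherical means preserve $\cH^{2,2}$, and $\int_{S^2}P_\omega=\frac{8\pi}3I$. So for $\phi\in X_1$ the pair $(\eta,a)$ lies in $\mathcal Y_1$ and reproduces $Y_0$ and $Y_{-1}$. Therefore $z\in\cH^{2,2}$. The terms in which a derivative falls on $\chi$ are of lower order, and interpolation gives
$$
\|J\phi\|_{\mathcal Y_1}\le C\|\phi\|_{X_1}+C(r_0)\|\phi\|_{X_0}.
$$
Finally, $\|\phi\|_\F\le T\|\phi\|_{\E(X)}$.
\end{proof}

\subsection{The nonlinear problem}\label{nonlin}
For $y=(\eta,A)$ with $|\eta'|\le\frac12$, let $e^A$ be the rotation generated by $A\times\cdot$, and put
$$
\Phi(x)=x+\eta(|x|),\qquad Q=Q_0e^A,\qquad V=Q\bar u,\qquad u^y=V\circ\Phi^{-1}.
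$$
The map $\Phi$ is a $C^1$-diffeomorphism. Its second derivatives are bounded by $C(|\eta''|+|\eta'|/r)$, which is a radial function in $L^2(dr)$. For radial $\beta$ we have
\begin{equation}\label{rad}
\|\beta F\|_{L^2}\le\|\beta\|_{L^2(dr)}\sup_{r\le r_0}\|F\|_{L^2(\partial B_r)} .
\end{equation}
By \eqref{rad} and \eqref{trace}, composition with $\Phi^{\pm1}$ preserves $H^2$. Moreover $h_{\eta(0)}\circ\Phi-h\in H^2$, by Lemma \ref{module} applied to $(\eta-\eta(0))/r$. This proves:
\begin{equation}\label{comp}
\begin{gathered}
v\text{ is a hedgehog map with defect }\eta(0)\text{ if and only if}\\
v\circ\Phi\text{ is one with defect }0.
\end{gathered}
\end{equation}
The matrix $R$ is the same for both, and the $H^2$-bounds change at most by a factor $C(1+\|\eta\|_{H^2})$. In particular, $u^y$ is a hedgehog map.

With $(m^{ij})=(D\Phi^TD\Phi)^{-1}$, the chain rule shows that $u^y$ solves \eqref{F} if and only if
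$$
\cF(y):=P_{\bar u}Q^{-1}\Big[V_t-m^{ij}\partial_{ij}V-DV(D\Phi)^{-1}\big(\eta_t-m^{ij}\partial_{ij}\eta\big)-g\Big]=0 .
$$

\begin{lemma}\label{N}
Write $\cF(y)=(\partial_t-\cL)\Pi y+\cN(y)$. For every $M$ and all sufficiently small $T$, the map $\cN$ is smooth from the ball of radius $M$ in $\E(\mathcal Y)$ to $\F$, and
$$
\|\cN(0)\|\le CT^{1/8},\qquad\|D\cN(y)\|\le Cr_0^{1/2}+C(M)T^{1/8}.
$$
The constant $C$ does not depend on $r_0$ or $M$.
\end{lemma}

\begin{proof}
Let
$$
\|y\|_*=\|\eta\|_{C^1}+\|A\|_{L^\infty}+\|\nabla A\|_{L^3}+\sup_{r\le r_*}\|\nabla A\|_{L^2(\partial B_r)} .
$$
The Gagliardo--Nirenberg inequalities and \eqref{trace} give $\|y\|_*\le C\|y\|_{\mathcal Y_0}^{1/4}\|y\|_{\mathcal Y_1}^{3/4}$. Interpolating between (R6) and $\|y(t)\|_{\mathcal Y_0}\le T^{7/8}\|y\|_{\E(\mathcal Y)}$, we get
\begin{equation}\label{small}
\sup_t\|y(t)\|_*\le CT^{1/8}\|y\|_{\E(\mathcal Y)} .
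\end{equation}

The only term of $\cF$ that contains $\nabla^2\bar u$ is
$$
P_{\bar u}m^{ij}\partial_{ij}\bar u=\tau(\bar u)+P_{\bar u}(m^{ij}-\delta^{ij})\partial_{ij}\bar u .
$$
Here $\tau(\bar u)$ is smooth and vanishes in $B_{2r_*}$. Consequently $\cF(y)$ is a finite sum of the following expressions, multiplied by smooth functions of $(\bar u,Q_0,A,\nabla\eta)$:
\begin{enumerate}
\item[(a)] $A_t$, $\nabla^2A$, $\nabla A\otimes\nabla\bar u$, $\eta_t\otimes\nabla\bar u$, $\nabla^2\eta\otimes\nabla\bar u$, $\nabla\eta\otimes\nabla^2\bar u$;
\item[(b)] $\nabla A\otimes\nabla A$, $\eta_t\otimes\nabla A$, $\nabla^2\eta\otimes\nabla A$;
\item[(c)] $\eta_t\otimes\nabla Q_0$, $\nabla^2\eta\otimes\nabla Q_0$;
\item[(d)] $\nabla Q_0\otimes\nabla A$, $\nabla^2Q_0$, $\nabla Q_0\otimes\nabla\bar u$, $\tau(\bar u)$, $g$.
\end{enumerate}
The coefficients are smooth maps from the ball into $L^\infty$. By \eqref{small} their derivatives have norm $O(T^{1/8})$.

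The expressions (a) are bounded linear maps into $L^8_tL^2_x$, by Hardy's inequality. Their coefficients do not involve $Q_0$. If we freeze these coefficients at $y=0$, the terms add up to
$$
(A_t-\Delta A)\times\bar u-2P_{\bar u}(\partial_iA\times\partial_i\bar u)-(\eta_t-\Delta\eta)\cdot\nabla\bar u+2P_{\bar u}\partial_i\eta^k\partial_{ik}\bar u .
$$
Since $\cL\partial_k\bar u=0$ on the support of $\eta$, this equals $(\partial_t-\cL)\Pi y+P_{\bar u}(A\times\tau(\bar u))$.

The expressions (b) are bilinear. By H\"older's inequality and \eqref{rad}, one factor is controlled by $\sup_t\|y\|_*$ and the other by $\|y\|_{\E(\mathcal Y)}$. The expressions (c) are linear with norm $O(r_0^{1/2})$, by \eqref{rad} and \eqref{trace}. The expressions (d) are bounded in $L^2$ by $C(1+\|y\|_*)$ at each time. Both estimates now follow from \eqref{small}.
\end{proof}

\begin{proposition}\label{exist}
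There are $T>0$, depending only on $g$ and the bounded set containing $u_0$, and $y_1\in\E(\mathcal Y)$ such that $u=u^{y_1}$ solves \eqref{F}. It is a hedgehog flow on compact subintervals of $(0,T)$, and its singular points are hedgehog points. Moreover $u(t)\to u_0$ in $H^1$ as $t\to0$.
\end{proposition}

\begin{proof}
Choose first $r_0$ and then $T$ small. By Lemmas \ref{MR}--\ref{N}, the map
$$
\phi\mapsto-(\partial_t-\cL)^{-1}\cN(J\phi)
$$
is a contraction of the unit ball of $\E(X)$; this is the scheme of Cl\'ement and Li \cite{CL}. Let $\phi$ be the fixed point and $y_1=J\phi$. The convergence at $t=0$ follows from \eqref{small}.

For regularity in time we use Angenent's parameter trick \cite{An}. On a slightly shorter interval, $\phi_\lambda(t)=\phi(\lambda t)$ solves the same equation with $\lambda^{-1}\partial_t$ and $g(\lambda t)$ in place of $\partial_t$ and $g$. This equation is smooth in $(\lambda,\phi)$, and its derivative in $\phi$ at $\lambda=1$ is invertible. So $\lambda\mapsto\phi_\lambda$ is smooth near $\lambda=1$, and hence $y_1\in C^\infty((0,T);\mathcal Y_1)$. In particular $\xi=\eta|_{r=0}$ and $R=e^{A}|_{x=0}$ are smooth. Off the defect, $u$ is smooth by parabolic bootstrapping.

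It remains to prove \eqref{exp}. Fix $t$, and normalize so that $\xi=0$ and $R=I$. We have $u_t\circ\Phi=V_t-\eta_t\cdot(\nabla u)\circ\Phi$, where $V_t$ is bounded and $\eta_t=\dot\xi+O(r^{3/2})$. Write $u=\sqrt{1-|z|^2}\,\omega+z$ with $z\perp\omega$ and $z\in\cH^{2,2}$. Applying $P_\omega$ to the equation gives
$$
\cL z=-r^{-1}P_\omega\dot\xi+O\big(1+|\nabla z|^2+|z|^2/r^2\big).
$$
If $z\in\cH^{2,\gamma}$, the quadratic terms lie in $\cH^{0,2\gamma-7/2}$, by Sobolev's inequality on dyadic annuli. So the right side is in $\cH^{0,1/2-\eps}$, and Lemma \ref{Kon} yields $z\in\cH^{2,5/2-\eps}$. Since $\cL(rP_\omega c)=2r^{-1}P_\omega c$, it follows that
$$
\cL\big(z+\tfrac r2P_\omega\dot\xi\big)\in\cH^{0,3/2-2\eps}.
$$
The only indicial root in $[\frac12,2]$ is $\mu_2^+$. A second application of Lemma \ref{Kon} gives \eqref{exp}.
\end{proof}

\begin{remark}\label{wave}
The map $\cL:\cH^{2,2}(B_1)\to L^2(B_1)$ is onto, because $\frac12$ is not an indicial root. For small $c\in\R^3$, the implicit function theorem therefore gives a hedgehog map $v=\sqrt{1-|z|^2}\,\omega+z$ with $\tau(v)=-c\cdot\nabla v$. As in Lemma \ref{suit}, $v(x-tc)$ is a suitable solution. Its defect has velocity $c$, and rescaling gives all velocities.
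\end{remark}

\subsection{Uniqueness of hedgehog flows}\label{unique}
\begin{proposition}\label{hf}
A hedgehog flow on $[0,T_1]$ is determined by its initial value. Its singular points in $0<t<T_1$ are hedgehog points.
\end{proposition}

\begin{proof}
Let $u$ be a hedgehog flow with $u(0)=u_0$ and defect $\xi(t)$. Let $y_1=(\eta_1,A_1)$ be as in Proposition \ref{exist}. We show that $u=u^{y_1}$ on a short interval $[0,T]$. In Steps 1 and 2 the constants may depend on $u$ and $r_0$, but not on $T$.

\emph{Step 1: the position of the defect is a trace.} Let $\psi\ge0$ be a nonzero radial test function supported in $\{1<|x|<2\}$. The function $m(b)=\int h(x+b)\psi(x)\,dx$ vanishes at $b=0$, and $Dm(0)$ is a positive multiple of $I$. Put $w=u-Rh_\xi$, so that $|w|\le C|x-\xi|^{1/2}$. For small $\rho$, consider the equation
$$
\int u(c+\rho x,t)\psi(x)\,dx=0 .
$$
As a function of $b=(c-\xi)/\rho$, its left side is $Rm(b)+O(\rho^{1/2})$ in $C^1$. So it has a unique solution $c=\xi_\rho(t)$ with $b$ small. With $D_\rho=\{\rho/2<|x-\xi|<3\rho\}$, the implicit function theorem gives
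$$
|\xi_\rho-\xi|\le C\rho^{3/2}\big\||x-\xi|^{-2}w\big\|_{L^2(D_\rho)},\qquad|\dot\xi_\rho|\le C\rho^{-1/2}\|u_t\|_{L^2(D_\rho)} .
$$
Take a dyadic partition of unity $(\theta_k)$ on the half-line, and put
$$
\eta(r,t)=\sum_{k\ge k_0}\theta_k(r)\big(\xi_{2^{-k}}(t)-\xi_{2^{-k}}(0)\big),
$$
where $k_0$ is large. Summing the squares of the two estimates shows that $(\eta,0)$ is bounded in $L^\infty_t\mathcal Y_1\cap W^{1,\infty}_t\mathcal Y_0$. Its trace is $(\xi,0)$.

Among all $(\tilde\eta,0)\in\E(\mathcal Y)$ with $\tilde\eta|_{r=0}=\xi-\eta_1|_{r=0}$, choose one of minimal norm. Let $\Phi_2$ be the diffeomorphism defined by $\eta_1+\tilde\eta$, and put $W=Q_0^{-1}(u\circ\Phi_2)$. By \eqref{comp}, $W(t)$ is a hedgehog map with defect $0$, and its $H^2$-bounds lie in $L^8(0,T)$. By the chain rule and \eqref{rad}, $W_t\in L^8_tL^2_x$. By \eqref{small} and the compactness of bounded sets, $\sup|W-\bar u|\to0$ as $T\to0$.

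\emph{Step 2: so is the rotation.} The radial matrix function
$$
\mathsf M=\frac3{4\pi}\int_{S^2}W(r\omega,t)\otimes\omega\,d\omega
$$
lies in $L^8_tH^2_x\cap W^{1,8}_tL^2_x$ on $B_{r_*}$. It is uniformly close to $I$, and it equals $R(t)$ at $r=0$. Let $\lambda$ be a smooth function on matrices with $\lambda(e^a)=a$ for small $a$. Then $a=\chi\lambda(\mathsf M)$ satisfies $(0,a)\in\E(\mathcal Y)$ and $e^a|_{x=0}=R$.

Choose $(0,\tilde a)\in\E(\mathcal Y)$ of minimal norm with the same trace as $(0,a-A_1)$, and put $b=A_1+\tilde a$. Then $W-e^b\bar u\in H^2$ vanishes at the defect. The equation $e^{b+\bar u\times z}\bar u=W$ has a unique small solution $z\perp\bar u$ at each point. This solution is a smooth function of $(\bar u,b,W-e^b\bar u)$ and vanishes with the last argument. By Lemma \ref{module}, $z\in L^8_t\cH^{2,2}\cap W^{1,8}_tL^2_x$. Thus
$$
y_2=y_1+(\tilde\eta,\tilde a+\bar u\times z)\in\E(\mathcal Y),\qquad u=u^{y_2},\qquad\cF(y_2)=0 .
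$$
The norms of $y_1$ and $y_2$ are bounded by some $M$ independent of $T$.

\emph{Step 3: comparison.} Let $\phi=\Pi(y_2-y_1)=\Pi(\tilde\eta,\tilde a)+z$. By Lemma \ref{Pi}, $J\phi$ has the same trace as $(\tilde\eta,\tilde a)$. Minimality gives $\|(\tilde\eta,\tilde a)\|\le C\|J\phi\|$, and hence $\|y_2-y_1\|\le C\|\phi\|$. For small $T$ this constant does not depend on $r_0$ or $u$. On the other hand, Lemmas \ref{MR} and \ref{N} give
$$
\|\phi\|\le\big(Cr_0^{1/2}+C(M)T^{1/8}\big)\|y_2-y_1\| .
$$
If $r_0$ was chosen small enough, then $y_2=y_1$ for small $T$.

The same argument applies at every initial time. So two hedgehog flows that agree at one time agree afterwards. It also follows that $u$ agrees with the solution of Proposition \ref{exist} started from $u(t_0)$ for as long as both are defined. Since the existence time in that proposition is uniform in $t_0$, the second assertion follows.
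\end{proof}

\subsection{Stationary maps close to a hedgehog}\label{ell}
Let $v$ be stationary with tension $f$, and put $\theta(x,\rho)=\rho^{-1}\int_{B_\rho(x)}|\nabla v|^2$. Radial test fields in \eqref{stat} give
\begin{equation}\label{mono}
\partial_\rho\theta\ge\frac2\rho\int_{\partial B_\rho(x)}|\partial_rv|^2-2\|f\|_{L^2}\,\rho^{-1/2}\theta^{1/2}.
\end{equation}
So $\theta^{1/2}+2\|f\|_{L^2}\rho^{1/2}$ is nondecreasing. By (R4), $v$ is $H^2$ near $x$ with a scale-invariant bound whenever $\theta(x,\rho)+\rho\|f\|_{L^2}^2$ is small. Hence $v$ is locally $H^2$ off a closed set $S_v$ of zero length.

\begin{proposition}\label{ellip}
There are $\eps,C>0$ with the following property. If $v$ is stationary in $B_4$ and $\|v-h\|_{H^1}+\|f\|_{L^2}\le\eps$, then
$$
\|v-Rh_\xi\|_{H^2(B_1(\xi))}\le C
$$
for some $\xi$ and $R\in O(3)$. Moreover $\xi\to0$ as $\eps\to0$.
\end{proposition}

\begin{proof}
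\emph{Step 1: a point of density at least $8\pi$.} As $\eps\to0$, the set $S_v\cap B_3$ shrinks to the origin and $v\to h$ uniformly on $\partial B_1$. So $v$ has degree $1$ on $\partial B_1$.

Suppose that $\theta(x,0+)<8\pi$ for all $x\in S_v\cap B_1$. Almost every sphere about $x$ misses $S_v$. We can therefore cover $S_v\cap B_1$ by finitely many small balls $U$ whose boundaries miss $S_v$ and satisfy
$$
c(U):=\int_{\partial U}|\nabla v|^2<8\pi .
$$
Define $c$ in the same way, using the reduced boundary, on the finite ring of sets generated by these balls. Like every weighted perimeter, it satisfies
$$
c(U\setminus U')+c(U'\setminus U)\le c(U)+c(U').
$$
If two sets of the cover overlap, we can thus remove the overlap from one of them and keep $c<8\pi$. This is the uncrossing argument for cuts in graphs. After finitely many steps the sets are disjoint, and their union has not changed.

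The pull-back of the normalized area form of $S^2$ is closed off $S_v$. Its flux through $\partial U$ is therefore the degree of $v$ on the boundary of a smooth domain containing the same part of $S_v$. This integer has modulus at most $c(U)/8\pi<1$, so it is zero. But these fluxes add up to the degree on $\partial B_1$, a contradiction. Hence $\theta(\xi,0+)\ge8\pi$ for some $\xi\in S_v\cap B_1$. We move $\xi$ to the origin.

\emph{Step 2: closeness at all scales.} As $\eps\to0$ we have $\theta(0,3)\to8\pi$. By \eqref{mono}, $\theta(0,\rho)\to8\pi$ uniformly in $\rho\le3$, and $\int_{B_3}|\partial_rv|^2/r\to0$. We claim that
$$
d(\rho)=\min_R\|v(\rho\,\cdot)-Rh\|_{H^1(B_1)}\to0\quad\text{uniformly in }\rho\le3 .
$$
The function $d$ is continuous and $d(3)\to0$. If the claim fails, there are a small $\kappa>0$ and a sequence of rescaled maps with $d=\kappa$. Their weak limit is nonconstant and homogeneous of degree zero. It is weakly harmonic, because the identity
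\begin{equation}\label{cons}
\dv(v\times\nabla v)=v\times\tau(v)
\end{equation}
passes to weak limits. By (R5), its integral of $|\nabla v|^2$ over $B_1$ is $8\pi$ times the modulus of its degree. So the degree is $\pm1$ and the convergence is strong. The limit is then stationary, and it equals some $Rh$ by (R5). This contradicts $d=\kappa$.

By (R4), the rescaled maps are now bounded in $H^2$ on each fixed annulus. The first order coefficients in \eqref{diff} are thus bounded in $L^6$. For $w=v-Rh$ and annuli $D'\Subset D''$ we obtain, at every scale,
\begin{equation}\label{int}
\|w\|_{H^2(D')}\le C\big(\|w\|_{L^2(D'')}+\|f\|_{L^2(D'')}\big).
\end{equation}

\emph{Step 3: a three-annulus inequality.} This step follows Simon's method \cite{Si}. Let $D=\{\frac12<r<2\}$, and put
$$
\ex(\rho)=\min_R\|v(\rho\,\cdot)-Rh\|_{L^2(D)},\qquad F(\rho)=\rho^{1/4}\|r^{1/4}f\|_{L^2(B_\rho)} .
$$
We claim that for each large $L$ there is a $C$ such that, for small $\eps$ and $\rho\le1/L$,
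\begin{equation}\label{three}
\ex(\rho)\le L^{-3/4}\sup_{\rho/L\le s\le L\rho}\ex(s)+CF(2L\rho).
\end{equation}
If not, take counterexamples $v_k$ with $\eps_k\to0$ and $C=k$, and rescale them to $\rho=1$. Let $m_k$ be the supremum in \eqref{three}, and let $R_k$ be optimal for $\ex(1)$. Then $m_k\to0$ and $F(2L)=o(m_k)$. By chaining overlapping annuli, $(R_k^{-1}v_k-h)/m_k$ is bounded in $L^2(\{\frac1{2L}<r<2L\})$. By \eqref{int}, a subsequence converges in $H^1_{loc}$ to a field $w\perp h$ with $\cL w=0$. In $L^2(D)$ this field satisfies
$$
\operatorname{dist}(w,\Kr)\ge L^{-3/4},\qquad\operatorname{dist}(w(s\,\cdot),\Kr)\le1\quad\text{for }L^{-1}\le s\le L .
$$

Now use \eqref{stat} with $X=\zeta(r)c$, where $c\in\R^3$, $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Since $\theta$ is bounded, the right side is at most $C\|r^{1/4}f_k\|\,\|r^{-1/4}\nabla v_k\|=o(m_k)$. The left side vanishes for $h$. Dividing by $m_k$ and passing to the limit gives
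$$
\int\zeta'(r)\,\partial_r\Big(r\int_{S^2}w(r\omega)\,d\omega\Big)dr=0 .
$$
So $w$ has no component in $\Kt$ that is constant in $r$. That is,
$$
w=Y_0+r^{-1}Y_{-1}+w',\qquad Y_0\in\Kr,\quad Y_{-1}\in\ker\Lambda,\quad w'\perp\ker\Lambda .
$$
The bound at $s=1/L$ gives $|Y_{-1}|\le C/L$. The function $n(r)=\|w'(r\,\cdot)\|_{L^2(S^2)}$ satisfies $(r\partial_r)^2n+r\partial_rn\ge4n$. It is at most $C$ at some radius comparable to $L$ and at some radius comparable to $1/L$. Comparison with $r^{\mu_2^\pm}$ gives $n\le C/L$ on $D$. Hence $L^{-3/4}\le C/L$ with an absolute constant, which is false for large $L$.

\emph{Step 4: summation.} Let $\ex_j$ be the supremum of $\ex$ on $[L^{-j-1},L^{-j}]$. These numbers are bounded, and for $j\ge1$
$$
\ex_j\le L^{-3/4}(\ex_{j-1}+\ex_j+\ex_{j+1})+CF(2L^{1-j}).
$$
By Fubini's theorem, $\sum L^jF(2L^{1-j})^2\le C\|f\|_{L^2}^2$. Multiply the inequality by $\min\{L^{j/2},ML^{-j/2}\}$ and take $\ell^2$-norms. If $3L^{-1/4}\le\frac12$, the first term on the right is absorbed. Letting $M\to\infty$ gives $\sum2^k\ex(2^{-k})^2\le C$.

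The optimal matrices $R_k$ at the scales $2^{-k}$ therefore converge to some $R$, and $\sum2^k|R_k-R|^2\le C$ by the discrete Hardy inequality. This means that $r^{-2}(v-Rh)$ is bounded in $L^2$. Summing \eqref{int} over dyadic annuli completes the proof.
\end{proof}

\begin{corollary}\label{class}
Let $v_*$ be a hedgehog map on $\T$, and let $S>0$. For some $\eps>0$, the stationary maps with $\|\tau(v)\|_{L^2}\le S$ and $\|v-v_*\|_{H^1}\le\eps$ form a bounded set of hedgehog maps.
\end{corollary}

\begin{proof}
Rescaling by a factor $\rho$ multiplies the $L^2$-norm of the tension by $\rho^{1/2}$. Apply Proposition \ref{ellip} at a small fixed scale around each defect of $v_*$. Apply (R4) at a smaller fixed scale elsewhere.
\end{proof}

\subsection{A bound for the time derivative}\label{slope}
Corollary \ref{class} applies only at times when $\|u_t\|_{L^2}$ is under control, and a weak solution has only $\|u_t\|_{L^2}\in L^2_t$. We close this gap with a substitute for convexity, in the spirit of the theory of curves of maximal slope \cite{AGS}.

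\begin{lemma}\label{convex}
Let $v$ belong to a bounded set $\cB$ of hedgehog maps, and let $v'\in H^1(\T;S^2)$. Put $w=v'-v$ and $\delta=\|w\|_{L^2}$. Then
\begin{align}
E(v)-E(v')&\le\langle\tau(v),w\rangle+C\delta^{1/2}\|w\|_{H^1}^{3/2},\label{c1}\\
\|w\|_{H^1}^2&\le2\big(E(v')-E(v)\big)+C\delta^{2/3}.\label{c2}
\end{align}
If also $v'\in\cB$, then \eqref{c2} holds with $\delta^{3/4}$ in place of $\delta^{2/3}$.
\end{lemma}

\begin{proof}
Since $v\cdot w=-\frac12|w|^2$, we have
\begin{equation}\label{id}
E(v')-E(v)+\langle\tau(v),w\rangle=\frac12\int\big(|\nabla w|^2-|\nabla v|^2|w|^2\big).
\end{equation}
Away from the defects, $\nabla v$ is bounded in $L^6$. Near a defect, placed at the origin, Lemma \ref{module} gives $v=Qh$ with $Q$ bounded in $H^2(B;O(3))$. Let $\chi$ be a radial cut-off in $B$ and $\hat w=Q^{-1}w$. By H\"older's and Hardy's inequalities, the integral in \eqref{id} is at least the sum over the defects of
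$$
I=\int\chi\big(|\nabla\hat w|^2-|\nabla h|^2|\hat w|^2\big)=\int\chi\big(|\nabla(h+\hat w)|^2-|\nabla h|^2\big),
$$
minus $C\|w\|_{L^3}\|w\|_{H^1}$. The second expression for $I$ uses $\nabla\chi\cdot\nabla h=0$.

We estimate $I$ with Lin's null Lagrangian \cite{L87},
$$
N(a,b)=\dv a\,\dv b-\partial_ia^j\partial_jb^i=\dv\big(b\dv a-(b\cdot\nabla)a\big).
$$
For unit vector fields $N(a,a)\le|\nabla a|^2$, with equality for $a=h$. Therefore
$$
I\ge\int\chi\big(2N(h,\hat w)+N(\hat w,\hat w)\big)\ge2\int\frac{\chi'}r|\hat w|^2-C\|\hat w\|_{L^2}\|\nabla\hat w\|_{L^2}.
$$
Since $\|w\|_{L^3}\le C\delta^{1/2}\|w\|_{H^1}^{1/2}$, this proves \eqref{c1}.

Next, $|w|\le2$ gives $\|w\|_{L^3}^2\le C\delta^{4/3}$. By \eqref{id}, it remains to bound $\int|w|^2/r^2$ near each defect. Splitting the integral at $r=\delta^{2/3}$ gives \eqref{c2}.

Finally, let $v'\in\cB$. We may assume that $\delta$ is small. Then $v'=Q'h_{\xi'}$ near the origin, and $Q,Q'$ are bounded in $C^{1/2}$. For all $R\in O(3)$ and $c\in\R^3$,
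$$
\|h-Rh_c\|_{L^2(B_1)}\ge c_0\big(|R-I|+\min\{1,|c|\}\big).
$$
This follows by linearization near $(I,0)$ and by compactness elsewhere. Applying it at the scale $\rho=\delta^{1/2}$ gives
$$
|Q(0)-Q'(0)|+\min\{1,|\xi'|/\rho\}\le C(\rho^{-3/2}\delta+\rho^{1/2})\le C\delta^{1/4}.
$$
So $|\xi'|\le C\delta^{3/4}$, and $|w|\le C\delta^{1/4}+C\min\{1,|\xi'|/r\}$ in $B_\rho$. Hence
$$
\int|w|^2/r^2\le C\big(\delta^{1/2}\rho+|\xi'|+\delta^2\rho^{-2}\big)\le C\delta^{3/4}.\qedhere
$$
\end{proof}

Call a weak solution $u\in L^\infty_tH^1_x\cap H^1_tL^2_x$ of \eqref{F} \emph{dissipative} if there is a set of times $\cT\ni0$ of full measure with the following properties. For $t\in\cT$ the map $u(t)$ is stationary with tension in $L^2$. With $\sigma(t)=\|\tau(u(t))+P_{u(t)}g(t)\|_{L^2}$, which equals $\|u_t\|_{L^2}$ almost everywhere,
\begin{equation}\label{EI}
E(u(t))+\int_s^t\sigma^2\le E(u(s))+\int_s^t\langle g,u_t\rangle\qquad\text{for }s<t\text{ in }\cT .
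\end{equation}

\begin{proposition}\label{bound}
Let $v_*$ be a hedgehog map and $S,M>0$. There are $\eps,T>0$ such that every dissipative solution with $\|g\|_{C^1}\le M$, $\sigma(0)\le S$ and $\|u(0)-v_*\|_{H^1}\le\eps$ is a hedgehog flow on the part of $[0,T]$ where it is defined.
\end{proposition}

\begin{proof}
For $S'>0$, let $\cB(S')$ be the bounded set of Corollary \ref{class} for the tension bound $S'+M|\T|^{1/2}$. Put $S_1=S+2$.

Let $s<t\le1$ lie in $\cT$, with $\sigma(s)\le S_1$ and $u(s)\in\cB(S_1)$. Put $w=u(t)-u(s)$, so that $\delta=\|w\|_{L^2}\le\int_s^t\sigma$. Since $u(s)\cdot w=-\frac12|w|^2$,
$$
\int_s^t\langle g,u_t\rangle\le\langle P_{u(s)}g(s),w\rangle+C\delta^2+C(t-s)\int_s^t\sigma .
$$
Hence \eqref{EI} and \eqref{c1} give
\begin{equation}\label{key}
\int_s^t\sigma^2\le\big(\sigma(s)+C(t-s)\big)\int_s^t\sigma+C\delta^{1/2}\|w\|_{H^1}^{3/2}.
\end{equation}
By \eqref{EI}, $E(u(t))-E(u(s))\le C(t-s)$. So \eqref{c2} bounds the last term in \eqref{key} by $C(\delta+t-s)$. The Cauchy--Schwarz inequality now yields
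\begin{equation}\label{crude}
\int_s^t\sigma^2\le C_1(t-s),\qquad\delta\le C(t-s),\qquad\|w\|_{H^1}\le C(t-s)^{1/3}.
\end{equation}

Put $S_2=S_1+2C_1^{1/2}$. By \eqref{crude} with $s=0$, we can choose $\eps$ and $T$ so that, for $i=1,2$ and $t\in\cT\cap[0,T]$, the bound $\sigma(t)\le S_i$ implies $u(t)\in\cB(S_i)$. If $\sigma(s)\le S_1$ and $\sigma(t)\le S_2$, the last part of Lemma \ref{convex} gives $\|w\|_{H^1}\le C(t-s)^{3/8}$. Then \eqref{key} improves to
\begin{equation}\label{fine}
\int_s^t\sigma\,\big(\sigma-\sigma(s)\big)\le C_2(t-s)^{17/16}.
\end{equation}

Let $c_0=\int_0^{1/2}(1-(1-x)^{1/16})\,dx$ and $K=2C_2/c_0$. Decrease $T$ so that $KT^{1/16}\le1$. Fix $t^*\in\cT\cap(0,T]$, and consider the increasing barrier
$$
b(t)=S_1-K(t^*-t)^{1/16}\in[S+1,S_1].
$$
Let $\bar t$ be the supremum of the times $s\in\cT\cap[0,t^*)$ with $\sigma(s)\le b(s)$. The time $0$ is one of them.

Suppose that $l=t^*-\bar t>0$, and take such a time $s$ with $\bar t-s\le l$. By \eqref{crude} there is a $t\in\cT\cap(\bar t+l/2,t^*)$ with $\sigma(t)\le S_2$. Almost everywhere on $(\bar t,t)$ we have $\sigma>b\ge1$ and $\sigma-\sigma(s)\ge b-b(\bar t)$. So the left side of \eqref{fine} is at least
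$$
c_0Kl^{17/16}-S_1^2(\bar t-s).
$$
Letting $s\to\bar t$ gives $c_0K\le C_2$, a contradiction.

Thus there are $t_k\to t^*$ in $\cT$ with $\sigma(t_k)\le S_1$. By \eqref{cons} and weak lower semicontinuity, $\sigma(t^*)\le S_1$. Hence $\|u_t\|_{L^2}\le S_1$ almost everywhere, and $u(t)\in\cB(S_1)$ for $t\in\cT$. By compactness, all $u(t)$ lie in a bounded set.
\end{proof}

\subsection{Proof of Theorem \ref{reg}}
Let $\rho_1$ be small, and let $p=(x,t)$ with $\frac14\le|x|\le\frac52$ and $|t|\le\rho_1$. Apply (R1), and average over $s_2\in(2\rho_1,3\rho_1)$. Since $h$ is smooth near $x$, we obtain
$$
\Psi(p,s)\le C\rho_1+C(\rho_1)\eps\qquad\text{for almost all }s\le2\rho_1 .
$$
Fix $\rho_1$ small and then take $\eps$ small. By (R2), $u$ is smooth on $\{\frac12\le r\le2\}\times[-\rho_2,\rho_2]$, where $\rho_2$ and the bounds on all derivatives depend only on $E_0$. After decreasing $\rho_2$ and $\eps$, we also have $|u-h|\le1$ there.

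On a large torus choose a map $v_*$ that equals $h$ in $B_4$, equals $-h_{x_1}$ near a second point $x_1$, and is smooth elsewhere. This is possible because the degrees add up to zero. Let $\chi=1$ on $B_1$ and $\chi=0$ outside $B_{3/2}$, and put
$$
\tilde u=\frac{\chi u+(1-\chi)v_*}{|\chi u+(1-\chi)v_*|},\qquad g=\tilde u_t-\tau(\tilde u).
$$
Then $g$ is smooth, with bounds depending only on $E_0$, and it vanishes in $B_1$ and near $x_1$. By \eqref{stat} and \eqref{LEI}, $\tilde u$ is a dissipative solution of \eqref{F} from almost every initial time.

Let $S$ exceed by $1$ the bound for $\|\tilde u_t\|_{L^2(\T\setminus B_1)}$. Take $T$ from Proposition \ref{bound}, and fix $\rho<\frac13\min\{T,\rho_2\}$. For a radial cut-off $\zeta$ that equals $1$ on $B_1$, \eqref{LEI} gives
$$
\int_s^t\int\zeta^2|u_t|^2\le\int\zeta^2\big(|\nabla u(s)|^2-|\nabla u(t)|^2\big)+4\int_s^t\int|\zeta'|^2|\partial_ru|^2 .
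$$
Choose $s\in(-2,-1)$ and $t\in(-\rho,0)$ at which $u$ is close to $h$ in $H^1$. Since $\partial_rh=0$, the right side tends to zero with $\eps$. So for small $\eps$ there is an admissible initial time $t_0\in(-2\rho,-\rho)$ at which $\sigma\le S$ and $\tilde u$ is as close to $v_*$ as Proposition \ref{bound} requires.

Thus $\tilde u$ is a hedgehog flow on $[t_0,\rho]$. Its defects are $x_1$ and one point in $B_{1/2}$. Since $\tilde u=u$ in $B_1$, Proposition \ref{hf} finishes the proof. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{CSc}}
We follow the dimension reduction of Federer, Almgren and White \cite{Wh}.

\emph{Compactness below density two.} Let $\Theta(p_0)<2$, and move $p_0$ to the origin. By (R1) there is a $\kappa>0$ with $\Psi(p,s)\le2-\kappa$ for $p$ near $0$ and almost all small $s$. Let $\lambda_k\to0$ and $u_k(x,t)=u(\lambda_kx,\lambda_k^2t)$. By \eqref{cyl} and \eqref{LEI}, the $u_k$ satisfy the bounds required in (R3) on all compact subsets of $\R^3\times\R$.

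Let $U$ be a weak limit, with defect measures $\nu_t$. For almost every $t$, and all $x$ and $s$,
$$
s\int G_s(\cdot-x)\,d\nu_t\le2-\kappa .
$$
If $\nu_t\neq0$, then by (R3) it has an approximate tangent line of multiplicity at least $8\pi$ at some point. The integral of $G_s$ over a line through the origin is $(4\pi s)^{-1}$. So the lower limit of the left side as $s\to0$ is at least $2$ at that point, which is impossible. Hence $\nabla u_k\to\nabla U$ in $L^2_{loc}$, and $U$ is suitable.

By (R1), $x\cdot\nabla U+2tU_t=0$ for $t<0$, and $U$ has density $\Theta(0)$ at the origin. If $U$ is constant for $t<0$, then $\Theta(0)=0$ and the origin is regular by (R2).

\emph{Accumulation forces a hedgehog point.} Suppose that the origin is singular, and that there are points $p_k=(x_k,t_k)\to0$ with
$$
p_k\ne0,\qquad t_k\le0,\qquad\liminf\Theta(p_k)\ge\Theta(0).
$$
Take $\lambda_k=|x_k|+|t_k|^{1/2}$. Along a subsequence, the rescaled points converge to some $(x_*,t_*)\neq0$ with $t_*\le0$. Averages of $\Psi(p,s)$ in $s$ are continuous in $p$. Therefore the dissipation term in (R1), centered at $p_k$ and taken over $s\le C\lambda_k^2$, tends to zero. It follows that
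$$
(x-x_*)\cdot\nabla U+2(t-t_*)U_t=0\qquad\text{for }t<t_* .
$$
Subtracting the identity at the origin gives $x_*\cdot\nabla U+2t_*U_t=0$ for $t<t_*$. Since $U$ is invariant under parabolic scaling, the two terms vanish separately for all $t<0$.

If $x_*\ne0$, then $U=W(x'/\sqrt{-t})$ with $x'\in\R^2$. The map $W$ is stationary with tension $\frac12x'\cdot\nabla W$. Testing \eqref{stat} with $X=x'e^{-|x'|^2/4}$ gives
$$
\int|x'|^2|\nabla W|^2e^{-|x'|^2/4}\,dx'=0 .
$$
So $U$ is constant for $t<0$, which is excluded. Hence $t_*<0$, and $U=\psi(x/|x|)$ is static for $t<0$. Its density is $|\deg\psi|\in(0,2)$, so $U=Rh$ by (R5). Theorem \ref{reg} applies to $R^{-1}u_k$ for large $k$, and the origin is a hedgehog point.

\emph{Countability.} Let $\cZ$ be the set of singular points in $\{\Theta<2\}$ that are not hedgehog points. It is relatively closed. By the previous step, each $p=(x,t)\in\cZ$ has an integer $k$ such that
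$$
\Theta(p')\le\Theta(p)-1/k\qquad\text{whenever }0<|p'-p|<1/k\text{ and }t'\le t .
$$
Points of $\cZ$ with the same $k$ and with densities in the same interval $[j/k,(j+1)/k)$ are then at mutual distance at least $1/k$. So $\cZ$ is countable. This proves Theorem \ref{main}.

For Corollary \ref{CSc}, note that (R1) holds for \eqref{GL} and passes to the limit measure. As above, (R3) gives $\nu_t=0$ in $\{\Theta^*<2\}$. There the gradients converge strongly and the potential energy tends to zero. The analogues of \eqref{stat} and \eqref{LEI} for \eqref{GL} thus pass to the limit, so $u$ is suitable and $\Theta=\Theta^*$. On $\R^3$ the monotonicity formula holds without cut-off and error term, and $e_\eps(u_0)=|\nabla u_0|^2$. Hence $\Theta^*$ is bounded by the left side of \eqref{entropy}. \qed

\subsection{Proof of Theorem \ref{uniq}}
Existence follows from Proposition \ref{exist} with $g=0$ and Lemma \ref{suit}. Now let $u$ be any suitable solution on $(0,T)$ with initial value $u_0$ whose singular points are hedgehog points. Let $u'$ be another suitable solution with initial value $u_0$. Suppose that they agree on $[0,t_1]$ for some $0\le t_1<T$.

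The map $u(t_1)$ is a hedgehog map, so it is stationary with tension in $L^2$. By \eqref{LEI}, both solutions satisfy \eqref{EI} for almost all $s<t$. They also satisfy it for $s=t_1$. For $t_1=0$ this follows from the definition of the initial value. For $t_1>0$ it follows because $E(u(s))\to E(u(t_1))$ as $s\uparrow t_1$.

By Proposition \ref{bound}, both solutions are hedgehog flows on a short interval beginning at $t_1$. By Proposition \ref{hf} they agree there. Since both are continuous in $L^2$, they agree on $[0,T)$. \qed

\section{Appendix}

\subsection{Mellin Sobolev spaces}\label{mellin}
On a ball $B$ about the origin, $\cH^{k,\gamma}$ is the space of functions with $r^{j-\gamma}\nabla^jz\in L^2$ for $0\le j\le k$. This is the space $\cH^{k,\gamma}_2$ of \cite{RS} for the cone over $S^2$. Elements of $\cH^{2,\gamma}$ are $O(r^{\gamma-3/2})$. Hardy's inequality, applied in $\R^3$ and along rays, gives
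$$
\cH^{2,2}=\{w\in H^2(B):w(0)=0\}
$$
with equivalent norms. The divergence theorem for $|F|^2\omega$ and Hardy's inequality give
\begin{equation}\label{trace}
\|F\|^2_{L^2(\partial B_r)}\le C\|F\|_{L^2(B_r)}\|F\|_{H^1(B)}\le Cr\|F\|^2_{H^1(B)} .
\end{equation}

\begin{lemma}\label{module}
Let $\Gamma(\omega,a,w)$ be smooth with $\Gamma(\omega,a,0)=0$. Let $a\in H^2$ and $w\in\cH^{2,2}$ take values in a fixed compact set on which $\Gamma$ is defined. Then $\Gamma(\omega,a,w)\in\cH^{2,2}$, with norm at most $C(\|a\|_{H^2}+\|w\|_{H^2})$.
\end{lemma}

\begin{proof}
The second derivatives are bounded by a constant times
$$
|w|/r^2+(|\nabla w|+|\nabla a|)/r+|\nabla w|^2+|\nabla a|^2+|\nabla^2w|+|\nabla^2a| .
$$
Apply Hardy's inequality and $\|\nabla a\|_{L^4}^2\le C\|a\|_{L^\infty}\|a\|_{H^2}$.
\end{proof}

The next lemma is Kondrat'ev's theorem \cite{Ko} for the operator \eqref{Jac}. It is the counterpart of the description of the maximal domain in \cite{RS,SS}.

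\begin{lemma}\label{Kon}
Let $\gamma<\gamma'$, and suppose that neither $\gamma-\frac32$ nor $\gamma'-\frac32$ is an indicial root. Let $z\perp h$, $z\in\cH^{0,\gamma}$ and $\cL z\in\cH^{0,\gamma'-2}$ on the punctured ball. Then, on a smaller ball,
$$
z=z'+\sum r^\mu Y_\mu,\qquad z'\in\cH^{2,\gamma'},\qquad\Lambda Y_\mu=\mu(\mu+1)Y_\mu .
$$
The sum is over the indicial roots in $(\gamma-\frac32,\gamma'-\frac32)$. All terms are bounded by the two given norms.
\end{lemma}

\begin{proof}
Interior estimates on dyadic annuli give $z\in\cH^{2,\gamma}$. After a cut-off, the Mellin transform turns $r^2\cL$ into $\mu(\mu+1)-\Lambda$. The inverse of this family has simple poles at the indicial roots, and its residues are multiples of the eigenprojections of $\Lambda$. On vertical lines without poles it gains two derivatives, uniformly in the parameter. Shift the contour from $\operatorname{Re}\mu=\gamma-\frac32$ to $\operatorname{Re}\mu=\gamma'-\frac32$, and apply Plancherel's theorem.
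\end{proof}

\subsection{Results quoted from the literature}\label{quoted}
\begin{enumerate}
\item[(R1)] \emph{Monotonicity} \cite{St88,CS,Fe,LW}. For a suitable solution, $p=(x_0,t_0)$, and small $s_1<s_2$ with $t_0-s_1$ and $t_0-s_2$ outside a null set,
$$
\Psi(p,s_1)+\int_{s_1}^{s_2}\frac1{4s}\int\chi^2\big|(x-x_0)\cdot\nabla u-2su_t\big|^2G_s\,dx\,ds\le\Psi(p,s_2)+Cs_2 .
$$
Here $C$ depends only on $\chi$, on the distance from $x_0$ to $\{\chi\neq1\}$, and on the space-time integral of $|\nabla u|^2$ over the support of $\chi$. The same holds for \eqref{GL} with $e_\eps(u)$ in place of $|\nabla u|^2$.

\item[(R2)] \emph{Small energy regularity} \cite{Fe,CLL,LW}. There is an $\eps_0>0$ such that a suitable solution is smooth in the half-size cylinder, with scale-invariant bounds on all derivatives, if the left side of
\begin{equation}\label{cyl}
\rho^{-3}\int_{t_0-\rho^2}^{t_0+\rho^2}\int_{B_\rho(x_0)}|\nabla u|^2\le C\operatorname*{ess\,sup}_{\rho^2\le s\le3\rho^2}\Psi\big((x_0,t_0+2\rho^2),s\big)
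\end{equation}
is at most $\eps_0$. Inequality \eqref{cyl} itself is immediate. Together with (R1), it shows that points of density zero are regular.

\item[(R3)] \emph{Defect measures} \cite{LW3,LW}, extending \cite{L99}. Let $u_k$ be suitable solutions, or solutions of \eqref{GL} with $\eps_k\to0$. Suppose that their energies at fixed times and the integrals $\iint|\partial_tu_k|^2$ are locally bounded. Then a subsequence converges weakly to a weak solution $u$. The measures $|\nabla u_k|^2dx\,dt$, respectively $e_{\eps_k}(u_k)\,dx\,dt$, converge to $(|\nabla u|^2dx+\nu_t)\,dt$. For almost every $t$, the measure $\nu_t$ is $1$-rectifiable, and its multiplicity is almost everywhere at least the integral $\int|\nabla\psi|^2$ of a nonconstant harmonic map $\psi:S^2\to S^2$. In particular it is at least $8\pi$.

\item[(R4)] \emph{Elliptic regularity.} There is an $\eps_0>0$ with the following property. If $v\in H^1(B_1;S^2)$, $\tau(v)=f\in L^2$, and $\rho^{-1}\int_{B_\rho(x)}|\nabla v|^2\le\eps_0$ for all $B_\rho(x)\subset B_1$, then $\|v\|_{H^2(B_{1/4})}$ is bounded in terms of $\|f\|_{L^2}$. Indeed, Sharp's main theorem \cite{Sh} with $n=3$, $p=2$ bounds $\nabla v$ in $L^4_{loc}$, and so $\Delta v\in L^2_{loc}$.

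\item[(R5)] \emph{Harmonic spheres} \cite{He,BCL}. A weakly harmonic map $\psi\in H^1(S^2;S^2)$ is smooth and holomorphic or antiholomorphic, with $\int|\nabla\psi|^2=8\pi|\deg\psi|$. The map $\psi(x/|x|)$ is stationary if and only if $\int|\nabla\psi|^2\omega\,d\omega=0$. If this holds and $|\deg\psi|=1$, then $\psi\in O(3)$.

\item[(R6)] \emph{Maximal regularity} \cite{dS,Am}. A self-adjoint operator that is bounded above has maximal $L^q$-regularity on $(0,T)$ for $1<q<\infty$. For $T\le1$ the constant depends only on $q$ and the upper bound. Moreover, $W^{1,q}(0,T;X_0)\cap L^q(0,T;X_1)$ embeds into $C([0,T];(X_0,X_1)_{1-1/q,q})$, uniformly in $T$ for functions that vanish at $t=0$.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Am} H. Amann. \emph{Linear and Quasilinear Parabolic Problems I}. Birkh\"auser, 1995.
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, 2008.
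\bibitem{An} S. Angenent. \emph{Nonlinear analytic semiflows}. Proc. Roy. Soc. Edinburgh A 115 (1990).
\bibitem{BDP} M. Bertsch, R. Dal Passo, A. Pisante. \emph{Point singularities and nonuniqueness for the heat flow for harmonic maps}. Comm. Partial Differential Equations 28 (2003).
\bibitem{BCGS} F. Bethuel, J.-M. Coron, J.-M. Ghidaglia, A. Soyeur. \emph{Heat flows and relaxed energies for harmonic maps}. In: Nonlinear Diffusion Equations and Their Equilibrium States 3, Birkh\"auser, 1992.
\bibitem{BCL} H. Brezis, J.-M. Coron, E. Lieb. \emph{Harmonic maps with defects}. Comm. Math. Phys. 107 (1986).
\bibitem{CHN} J. Cheeger, R. Haslhofer, A. Naber. \emph{Quantitative stratification and the regularity of harmonic map flow}. Calc. Var. Partial Differential Equations 53 (2015).
\bibitem{CLL} Y. Chen, J. Li, F.-H. Lin. \emph{Partial regularity for weak heat flows into spheres}. Comm. Pure Appl. Math. 48 (1995).
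\bibitem{CS} Y. Chen, M. Struwe. \emph{Existence and partial regularity results for the heat flow for harmonic maps}. Math. Z. 201 (1989).
\bibitem{CL} P. Cl\'ement, S. Li. \emph{Abstract parabolic quasilinear equations and application to a groundwater flow problem}. Adv. Math. Sci. Appl. 3 (1993/94).
\bibitem{Co} J.-M. Coron. \emph{Nonuniqueness for the heat flow of harmonic maps}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).
\bibitem{dS} L. de Simon. \emph{Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine}. Rend. Sem. Mat. Univ. Padova 34 (1964).
\bibitem{Fe} M. Feldman. \emph{Partial regularity for harmonic maps of evolution into spheres}. Comm. Partial Differential Equations 19 (1994).
\bibitem{FWWZ} H. Fu, W. Wang, K. Wu, Z. Zhang. \emph{Stratification and rectifiability of harmonic map flows via tangent measures}. Preprint, 2025.
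\bibitem{GGM} P. Germain, T.-E. Ghoul, H. Miura. \emph{On uniqueness for the harmonic map heat flow in supercritical dimensions}. Comm. Pure Appl. Math. 70 (2017).
\bibitem{GR} P. Germain, M. Rupflin. \emph{Selfsimilar expanders of the harmonic map flow}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
\bibitem{HL} R. Hardt, F.-H. Lin. \emph{Stability of singularities of minimizing harmonic maps}. J. Differential Geom. 29 (1989).
\bibitem{He} F. H\'elein. \emph{Harmonic Maps, Conservation Laws and Moving Frames}. Cambridge University Press, 2002.
\bibitem{HW} T. Huang, C. Wang. \emph{On uniqueness of heat flow of harmonic maps}. arXiv:1208.1470.
\bibitem{Ko} V. A. Kondrat'ev. \emph{Boundary value problems for elliptic equations in domains with conical or angular points}. Trudy Moskov. Mat. Obshch. 16 (1967).
\bibitem{L87} F.-H. Lin. \emph{A remark on the map $x/|x|$}. C. R. Acad. Sci. Paris S\'er. I 305 (1987).
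\bibitem{L99} F.-H. Lin. \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}. Ann. of Math. 149 (1999).
\bibitem{LW3} F.-H. Lin, C. Wang. \emph{Harmonic and quasi-harmonic spheres, Part III. Rectifiability of the parabolic defect measure and generalized varifold flows}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002).
\bibitem{LW} F.-H. Lin, C. Wang. \emph{The Analysis of Harmonic Maps and Their Heat Flows}. World Scientific, 2008.
\bibitem{LZZ} C. Luo, H. Zhang, Z. Zhang. \emph{Motion of singularities in the heat flow of harmonic maps into a sphere}. East Asian J. Appl. Math. 9 (2019).
\bibitem{PR} L. Pismen, B. Rubinstein. \emph{Motion of interacting point defects in nematics}. Phys. Rev. Lett. 69 (1992).
\bibitem{RS} N. Roidos, E. Schrohe. \emph{Asymptotics of solutions to the porous medium equation near conical singularities}. arXiv preprint, March 2025.
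\bibitem{SU} R. Schoen, K. Uhlenbeck. \emph{A regularity theory for harmonic maps}. J. Differential Geom. 17 (1982).
\bibitem{SS} E. Schrohe, J. Seiler. \emph{The resolvent of closed extensions of cone differential operators}. Canad. J. Math. 57 (2005).
\bibitem{Sh} B. Sharp. \emph{Higher integrability for solutions to a system of critical elliptic PDE}. Methods Appl. Anal. 21 (2014); arXiv:1112.1127.
\bibitem{Si} L. Simon. \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}. Ann. of Math. 118 (1983).
\bibitem{St88} M. Struwe. \emph{On the evolution of harmonic maps in higher dimensions}. J. Differential Geom. 28 (1988).
\bibitem{St} M. Struwe. \emph{Geometric evolution problems}. In: Nonlinear Partial Differential Equations in Differential Geometry, IAS/Park City Math. Ser. 2, 1996.
\bibitem{Wa} C. Wang. \emph{Well-posedness for the heat flow of harmonic maps and the liquid crystal flow with rough initial data}. Arch. Ration. Mech. Anal. 200 (2011).
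\bibitem{Wh} B. White. \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}. J. Reine Angew. Math. 488 (1997).
\end{thebibliography}

\end{document}
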